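\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\ad{\operatorname{ad}}
\def\sym{\operatorname{sym}}
\def\vol{\operatorname{vol}}
\def\N{\operatorname{N}}
\def\F{\mathbb{F}}
\def\R{\mathbb{R}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\p{\mathfrak{p}}
\def\z{\mathfrak{z}}
\def\n{\mathfrak{n}}
\def\LL{\mathcal{L}}
\newcommand{\mf}{\mathfrak}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Mass equidistribution on every closed horocycle]{Mass equidistribution of Hilbert modular eigenforms on every closed horocycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

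\begin{abstract}
Nelson proved that the mass of a nondihedral Hilbert modular eigenform of large weight equidistributes on the Hilbert modular variety. We show that, apart from a very sparse set of forms, it already equidistributes on every closed horocycle of height at most a small power of the weight. These horocycles are real tori of half the dimension of the variety, and the total mass of each is bounded above and below by positive constants. The number of forms of weight between $Q$ and $Q^2$ for which some such horocycle has discrepancy above $\eps$ is bounded independently of $Q$. The main step is a lower bound for sums of multiplicative functions over all boxes of square-root volume in a number field.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of main result}
Fix a totally real field $\F$ of degree $d$. An \emph{eigenform} is a normalized nondihedral holomorphic Hecke eigencuspform $f$ on $\mathrm{PGL}_2/\F$ of full level. Its weight $(k_1,\dotsc,k_d)$ consists of positive even integers, and we put $K=k_1\dotsb k_d$. Let $\mu$ be the uniform measure on the Hilbert modular variety and $\rho_f$ the multiple of $|f|^2$ with mean value $1$. Extending the theorem of Holowinsky and Soundararajan \cite{HS}, Nelson \cite{Ne} proved that
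\begin{equation}\label{eq:que}
\rho_f\,d\mu\longrightarrow d\mu\qquad\text{as }K\to\infty .
\end{equation}
See also Marshall \cite{Ma}.

We study the restriction of $\rho_f$ to individual submanifolds. The cusps are indexed by a fixed set of representatives $\z$ for the narrow class group. At each cusp there are coordinates $x+iy\in\mathbb{H}^d$ in which $\rho_f$ is periodic under $x\mapsto x+(\z\mf D)^{-1}$, where $\mf D$ is the different. Fixing $y\in\R_+^d$ gives a $d$-dimensional torus $\mathbb{T}=\R^d/(\z\mf D)^{-1}$. We call it a \emph{closed horocycle} of \emph{height} $y^\one=y_1\dotsb y_d$. With $dx$ the Haar probability measure, put
\[
\nu_{f,y}(\psi)=\int_{\mathbb{T}}\psi(x)\rho_f(x+iy)\,dx .
\]
We suppress the cusp from the notation. Every statement applies to all cusps at once.

\begin{theorem}\label{thm:main}
There are constants $c,C>0$, depending only on $\F$, with the following property. Let $Q\ge C$ and $0<\eps\le1$. Then all but at most $\exp(C\eps^{-10/3})$ of the eigenforms with $Q\le K\le Q^2$ satisfy
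\begin{equation}\label{eq:main}
c\le\nu_{f,y}(1)\le C
\qquad\text{and}\qquad
\left|\frac{\nu_{f,y}(\psi)}{\nu_{f,y}(1)}-\int_{\mathbb{T}}\psi\,dx\right|\le\eps\|\psi\|_{C^{d+1}}
\end{equation}
for every $y\in\R_+^d$ with $y^\one\le K^c$ and every $\psi\in C^{d+1}(\mathbb{T})$.
\end{theorem}

There is no condition on the relative sizes of the $k_i$, and the exceptional forms do not depend on the horocycle.

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item Let $\omega(Q)\to\infty$ arbitrarily slowly. There is a set of eigenforms, containing $O(\omega(Q)\log\log Q)$ of those with $K\le Q$, outside which $\nu_{f,y}/\nu_{f,y}(1)\to dx$ on every closed horocycle as $K\to\infty$.
\item For fixed $0<\delta<3/10$, the bounds \eqref{eq:main} hold with $\eps=(\log Q)^{-\delta}$ for all but $Q^{o(1)}$ eigenforms with $Q\le K\le Q^2$.
\item Under the Riemann hypothesis for symmetric power $L$-functions, \eqref{eq:main} holds with $\eps\ll(\log K)^{-3/10}$ for every eigenform of large weight.
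\end{enumerate}
\end{corollary}

Integrating over $y$ recovers \eqref{eq:que} for the forms in (1); see Remark \ref{rmk:que}. We also determine the total mass of almost every horocycle.

\begin{theorem}\label{thm:ae}
There is a set of eigenforms, containing at most $\exp(O((\log\log Q)^2))$ of those with $K\le Q$, outside which
\[
\int_\Omega|\nu_{f,y}(1)-1|\,d^\times y\longrightarrow0\qquad(K\to\infty)
\]
for every compact $\Omega\subset\R_+^d$.
\end{theorem}

The ideal statement is that $\nu_{f,y}\to dx$ for every $y$ and every sequence of eigenforms. We fall short of it in two ways. First, we cannot show unconditionally that there are no exceptional forms, so our theorem does not reprove \eqref{eq:que} for them. What we prove for every form is Theorem \ref{thm:individual}(a), which includes the sharp bound $\nu_{f,y}(1)\ll1$. Second, on a prescribed horocycle we find the total mass only up to a bounded factor.

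\subsection{Motivation}
For $\F=\mathbb{Q}$, Young \cite{Yo} conjectured that quantum unique ergodicity survives restriction to geodesics and horocycles. Theorem \ref{thm:main} proves the normalized horocycle version for holomorphic forms, over any totally real field, outside the exceptional set.

Rates of convergence in \eqref{eq:que}, such as that of Lester, Matom\"aki and Radziwi\l\l\ \cite{LMR}, do not reach a single horocycle. The density $\rho_f$ oscillates on the scale $k_i^{-1/2}$ in the $i$th variable, so restriction involves about $K^{1/2}$ transverse frequencies. Even the Lindel\"of hypothesis bounds each only by $K^{-1/2+o(1)}$.

Most earlier restriction theorems concern $\F=\mathbb{Q}$ and vertical geodesics. Zenz \cite{Ze} treats a density one set of holomorphic forms, Sun and Zhang \cite{SZ} treat Maass forms under the Lindel\"of hypothesis, and Guo \cite{Gu} treats the level aspect. For Maass forms on closed horocycles, Ghosh, Reznikov and Sarnak \cite{GRS} determine the total mass up to an arbitrarily small power of the eigenvalue. We know of no earlier proof of \eqref{eq:main}, even for $\F=\mathbb{Q}$ under the Riemann hypothesis.

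\subsection{Overview of proof}
Let $\lambda$ denote the Hecke eigenvalues of $f$, and take $y$ fixed. The $l$th Fourier coefficient of $\nu_{f,y}$ is essentially an average of $\lambda(n)\lambda(n+l)$ over a box containing about $X^{1/2}$ integers of norm about $X\asymp K$.

For $l\ne0$ we follow Holowinsky \cite{Ho} and Nelson in taking absolute values and sieving. We need the bound in short boxes and without any logarithmic loss, which we obtain by the method of Shiu \cite{Sh} and Nair--Tenenbaum \cite{NT}.

The main difficulty is the lower bound for $l=0$. Only about $X^{1/2}$ primes of norm above $X^{1/2}$ divide an element of the box. Distribution results such as Sato--Tate cannot prevent $\lambda$ from vanishing on so thin a set. We therefore construct, in every box, many elements whose prime factors all have norm $O(X^{1/2-2\gamma})$ for a fixed $\gamma>0$. Passing below $X^{1/2}$ requires cancellation in an exponential sum. An upper bound sieve can then remove the primes at which $\lambda$ is small. This is related to work on integers without large prime factors in short intervals \cite{FL,Ha}, and to the use of $\mf B$-free numbers to find nonzero Fourier coefficients \cite{KRW}.

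It remains to know that $|\lambda(\p)|$ is seldom near $0$ and often far from $1$. As nothing has been lost in the sieve, this is needed only for primes larger than a small power of $K$. Symmetric power functoriality \cite{NeT} and a log-free zero density estimate \cite{TZ} provide it with boundedly many exceptions.

Theorem \ref{thm:ae} uses a factorization in the style of Matom\"aki and Radziwi\l\l\ \cite{MR}.

\subsection{Plan for the paper}
Section \ref{sec:prelim} collects the results that we quote. In \S\ref{sec:key} we deduce Theorem \ref{thm:main} from a statement about individual forms and a count of exceptions. The former is proved in \S\S\ref{sec:reduction}--\ref{sec:lower} and Appendix \ref{sec:exp}, the latter in \S\ref{sec:count}. Theorem \ref{thm:ae} is proved in \S\ref{sec:ae}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Number fields and boxes}
Implied constants may depend on $\F$ and on the representatives $\z$. Let $\mf o$ be the ring of integers, $\Delta$ the discriminant and $\N$ the norm. Embed $\F$ in $\R^d$, multiply and divide vectors componentwise, and write $x^\one=x_1\dotsb x_d$ and $e(t)=e^{2\pi it}$.

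A \emph{box} is a product of intervals in $\R^d$. For any box $B$, fractional ideal $\mf a$ and $t\in\R^d$,
\begin{equation}\label{eq:count}
\#\bigl((t+\mf a)\cap B\bigr)=V+O(1+V^{1-1/d}),\qquad V=\frac{\vol B}{\sqrt\Delta\,\N\mf a}.
\end{equation}
To see this, multiply by an element of $\F^*$ to move $\mf a$ into a fixed finite set, and then by a unit to make the sides of $B$ comparable.

Let $\mathcal{M}$ be the set of multiplicative functions $g$ on integral ideals with $0\le g\le\tau^2$, where $\tau$ is the divisor function. Put
\[
E(g,X)=\exp\sum_{\N\p\le X}\frac{g(\p)-1}{\N\p}.
\]
By Mertens' theorem, $E(g,X)\gg1/\log X$, and replacing $X$ by a fixed power changes $E(g,X)$ by a bounded factor.

\subsection{The fundamental lemma}
\begin{lemma}\label{lem:sieve}
There is $s=s(\F)\ge1$ with the following property. Let $\mathcal{A}$ be a finite set with nonnegative weights and with subsets $\mathcal{A}_\p$. Suppose that for squarefree $\mf e$ the weight of $\bigcap_{\p\mid\mf e}\mathcal{A}_\p$ is $Z\prod_{\p\mid\mf e}\delta(\p)+r_{\mf e}$, where $Z\ge0$ and $0\le\delta(\p)\le\min(2/\N\p,3/4)$. Then for $z\ge2$ the weight of the complement of $\bigcup_{\N\p\le z}\mathcal{A}_\p$ is
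\[
\vartheta Z\prod_{\N\p\le z}(1-\delta(\p))+O\Bigl(\sum_{\N\mf e\le z^s}|r_{\mf e}|\Bigr),\qquad\tfrac12\le\vartheta\le\tfrac32 .
\]
\end{lemma}
This follows from \cite[Fundamental Lemma 6.3]{IK} on grouping the prime ideals above each rational prime.

\subsection{Eigenforms and their $L$-functions}
The eigenvalues $\lambda$ are real and satisfy $|\lambda|\le\tau$ \cite{Bl}, so $|\lambda|$ and $\lambda^2$ lie in $\mathcal{M}$. By Newton and Thorne \cite{NeT}, $\sym^mf$ is a cuspidal automorphic representation of $\mathrm{GL}_{m+1}/\F$ for every $m\ge1$. Its coefficient at $\p$ is $\lambda(\p^m)$, and its analytic conductor is $K^{O_m(1)}$. Write $\ad f=\sym^2f$. All $L$-functions are finite parts.

The Hadamard factorization \cite[Chapter 5]{IK} gives
\begin{equation}\label{eq:hadamard}
\sum_\varrho\Re\frac1{\sigma-\varrho}=\frac{L'}{L}(\sigma,\sym^mf)+O_m(\log K)\ll_m\frac1{\sigma-1}+\log K
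\end{equation}
for $1<\sigma\le2$, where $\varrho$ runs over the nontrivial zeros.

We use the theorem of Thorner and Zaman \cite{TZ} in the following form. Let $\pi$ run over the unitary cuspidal representations of $\mathrm{GL}_n/\F$ of analytic conductor at most $R$, with central character trivial on the diagonal $\R_+$. Then for $0\le\sigma\le1$,
\begin{equation}\label{eq:density}
\sum_\pi\#\{\varrho:L(\varrho,\pi)=0,\ \Re\varrho>\sigma,\ |\Im\varrho|\le R\}\ll_nR^{O_n(1-\sigma)}.
\end{equation}

The next lemma is familiar; compare \cite{HL} and \cite[Lemma 2.2]{Hu}.

\begin{lemma}\label{lem:L1}
For $X\ge K^{1/2}$ we have $L(1,\ad f)\asymp E(\lambda^2,X)$.
\end{lemma}
\begin{proof}
The logarithm of $\zeta_\F(s)^2L(s,\ad f)^3L(s,\sym^4f)$ has nonnegative coefficients. Hence each nontrivial zero $\varrho$ of $L(s,\ad f)$ satisfies
\[
3\Re\frac1{\sigma-\varrho}\le\frac2{\sigma-1}+O(\log K)\qquad(1<\sigma\le2).
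\]
This excludes $\varrho=1$. If $|1-\varrho|\le1/10$, taking $\sigma=1+10|1-\varrho|$ gives $|1-\varrho|\gg1/\log K$.

Put $\sigma_0=1+1/\log 2K$. For $1<\sigma\le\sigma_0$ we now have $\Re(\sigma-\varrho)^{-1}\ll\Re(\sigma_0-\varrho)^{-1}$, so \eqref{eq:hadamard} gives $L'/L(\sigma,\ad f)\ll\log K$. Thus $L(1,\ad f)\asymp L(1+1/\log X,\ad f)$ for $X\ge2K$. The last value is $\asymp E(\lambda^2,X)$ by the Euler product, since $\lambda(\p^2)=\lambda(\p)^2-1$. Mertens' theorem covers $K^{1/2}\le X<2K$.
\end{proof}

\section{The key arguments}\label{sec:key}
The characters of $\mathbb{T}$ are $e_l(x)=e(l\cdot x)$ with $l\in\z$. Put
\[
\mathcal{D}(f)=\sum_{\N\p\le K}\frac{(|\lambda(\p)|-1)^2}{\N\p}.
\]

\begin{theorem}\label{thm:individual}
There are $\gamma,\eta,\beta>0$, depending only on $\F$, such that the following hold for every eigenform with $K$ sufficiently large.
\begin{itemize}
\item[(a)] If $y^\one\le K^{1/3}$, then $\nu_{f,y}(1)\ll1$, and $\nu_{f,y}(e_l)\ll\|l\|^{1/2}e^{-\mathcal{D}(f)}$ for $0\ne l\in\z$.
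\item[(b)] Let $0<\kappa\le1$, and suppose that
\begin{equation}\label{eq:good}
\sum_{\substack{X^\eta<\N\p\le X\\ \lambda(\p)^2<\kappa}}\frac1{\N\p}\le\beta\qquad\text{for all }X\ge K^{1/2}.
\end{equation}
Then $\nu_{f,y}(1)\gg_\kappa1$ whenever $y^\one\le K^\gamma$.
\end{itemize}
\end{theorem}
\begin{proof}
See \S\ref{sec:reduction}.
\end{proof}

\begin{proposition}\label{prop:count}
There are $m_0,v_0\ge2$ and $\kappa\in(0,1]$, depending only on $\F$, with the following property. Let $v_0\le v\le\log Q$. Call an eigenform with $Q\le K\le Q^2$ \emph{regular} if no $L(s,\sym^mf)$ with $1\le m\le m_0$ vanishes in the disc $|s-1|<v/\log Q$.
\begin{itemize}
\item[(a)] At most $e^{O(v)}$ eigenforms in this range are not regular.
\item[(b)] A regular eigenform satisfies \eqref{eq:good} and $\mathcal{D}(f)\ge\frac3{10}\log v-O(1)$.
\end{itemize}
\end{proposition}
\begin{proof}
See \S\ref{sec:count}.
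\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $v=C_1\eps^{-10/3}$ with $C_1\ge v_0$ large. There are $O(Q^5)$ eigenforms with $K\le Q^2$, so the theorem is trivial if $v>\log Q$. Otherwise, discard the $e^{O(v)}$ forms that are not regular. For the rest, and for $y^\one\le K^{\min(\gamma,1/3)}$, we have $\nu_{f,y}(1)\asymp1$ and
\[
\nu_{f,y}(e_l)\ll\|l\|^{1/2}v^{-3/10}\qquad(l\ne0).
\]
The Fourier coefficients of $\psi$ are $O(\|l\|^{-d-1}\|\psi\|_{C^{d+1}})$. Summing over $l\neq0$ gives \eqref{eq:main} if $C_1$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (1), apply the theorem with $Q=2^{2^j}$ and with $\eps$ tending to zero slowly enough as $j\to\infty$. Part (2) is immediate. For (3), every form is regular with $Q=K$ and $v=\frac12\log K$.
\end{proof}

\begin{remark}\label{rmk:que}
Along a sequence satisfying \eqref{eq:main} with $\eps\to0$, one recovers \eqref{eq:que} as follows. Lift a vague limit of $\rho_f\,d\mu$ to $\mathbb{H}^d$. It is invariant under real translations and under a Hilbert modular group, hence under $\mathrm{SL}_2(\R)^d$. The mass above height $T$ is $O(T^{-1}+K^{-1/4})$, by Theorem \ref{thm:individual}(a) up to height $K^{1/3}$ and by \eqref{eq:m} beyond it. Finally, the components have equal mass because $f$ is orthogonal to its nontrivial quadratic twists.
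\end{remark}

\section{Reduction to sums over short boxes}\label{sec:reduction}
We deduce Theorem \ref{thm:individual} from two results on multiplicative functions, proved in \S\ref{sec:upper} and \S\ref{sec:lower}. For $0\ne n\in\z$ write $g(n)=g(n\z^{-1})$.

\begin{theorem}\label{thm:upper}
Let $0<\theta<1$, $X\ge2$ and $g_1,g_2\in\mathcal{M}$. Let $B$ be a box of volume $H\ge X^\theta$, and let $0\ne l\in\z$. Then
\begin{align*}
\sideset{}{'}\sum_{n\in\z\cap B}g_1(n)&\ll_\theta H\,E(g_1,X),\\
\sideset{}{'}\sum_{n\in\z\cap B}g_1(n)g_2(n+l)&\ll_\theta\|l\|^{1/2}H\,E(g_1,X)E(g_2,X),
\end{align*}
where the dash restricts each argument to a nonzero ideal of norm at most $X$.
\end{theorem}

\begin{theorem}\label{thm:lower}
There are $\gamma,\eta,\beta\in(0,1/4)$, depending only on $\F$, with the following property. Let $B=\prod_i[\xi_i,\xi_i+h_i]$ with $0<h_i\le\xi_i$. Suppose that $X=\xi^\one$ is sufficiently large and that $H=h^\one\ge X^{1/2-\gamma}$. Let $g\in\mathcal{M}$ and $0<\kappa\le1$, and suppose that
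\[
\sum_{\substack{X^\eta<\N\p\le X\\ g(\p)<\kappa}}\frac1{\N\p}\le\beta .
\]
Then $\sum_{n\in\z\cap B}g(n)\gg_\kappa H\,E(g,X)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:individual}]
By \cite[\S2]{Ne}, the Fourier expansion at the cusp $\z$ is
\[
f(x+iy)=\sum_{n\in\z\cap\R_+^d}\frac{\lambda(n)}{\N(n\z^{-1})^{1/2}}\,e(n\cdot x)\prod_i(n_iy_i)^{k_i/2}e^{-2\pi n_iy_i},
\]
and the mean of $|f|^2$ is a constant multiple of $L(1,\ad f)\prod_i(4\pi)^{-k_i}\Gamma(k_i)$. Let
\[
w(t)=\prod_i\frac{t_i^{k_i-1}e^{-t_i}}{\Gamma(k_i)}\quad(t\in\R_+^d),\qquad w(t)=0\quad\text{otherwise}.
\]
Then, for a constant $c_\F>0$,
\begin{equation}\label{eq:fourier}
\nu_{f,y}(e_l)=\frac{c_\F\N\z\;y^\one}{L(1,\ad f)}\sum_{n\in\z}\lambda(n)\lambda(n+l)\sqrt{w(4\pi ny)\,w(4\pi(n+l)y)}.
\end{equation}

Put $\xi_i=k_i/4\pi y_i$, $h_i=\sqrt{k_i}/4\pi y_i$, $X=\xi^\one$ and $H=h^\one=XK^{-1/2}$. Thus $y^\one K^{-1/2}\asymp1/H$. For $j\in\mathbb{Z}^d$ let
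\[
B_j=\prod_i[\xi_i+j_ih_i,\ \xi_i+(j_i+1)h_i].
\]
Stirling's formula and the concavity of $\log w$ give, for some $c_0>0$ and uniformly in $k_i\ge2$,
\[
w(4\pi ny)\ll K^{-1/2}e^{-c_0\|j\|}\quad(n\in B_j),\qquad w(4\pi ny)\gg K^{-1/2}\quad(n\in B_0).
\]

Suppose that $y^\one\le K^{1/3}$. Then $X\gg K^{2/3}$ and $H\gg X^{1/4}$. Split \eqref{eq:fourier} according to $n\in B_j$ and $n+l\in B_{j'}$. Elements of $B_j$ have norm $O((1+\|j\|)^dX)$. By the divisor bound and \eqref{eq:count}, the terms with $\|j\|+\|j'\|>X$ are negligible. To the others apply Theorem \ref{thm:upper} with $X^{d+2}$ in place of $X$. With Lemma \ref{lem:L1}, this gives $\nu_{f,y}(1)\ll1$ and
\[
\nu_{f,y}(e_l)\ll\|l\|^{1/2}\frac{E(|\lambda|,X)^2}{E(\lambda^2,X)}\ll\|l\|^{1/2}e^{-\mathcal{D}(f)}\qquad(l\ne0).
\]
This proves (a).

If $y^\one\le K^\gamma$, then $X\gg K^{1-\gamma}$, and so $H\ge X^{1/2-\gamma}$ for large $K$. For $l=0$ all terms of \eqref{eq:fourier} are nonnegative. Keeping those in $B_0$ and applying Theorem \ref{thm:lower} and Lemma \ref{lem:L1} proves (b).
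\end{proof}

\section{Upper bounds in short boxes}\label{sec:upper}
We prove the second bound of Theorem \ref{thm:upper}. The first follows by omitting $n+l$ throughout. We may assume that $X$ is large. Put $Y=X^{\eta_0}$ with $\eta_0=\theta/10ds$, where $s$ is as in Lemma \ref{lem:sieve}. Define $A$ by $e^{A/2}=2\cdot4^{1/\eta_0}$, and put $C_0=e^{10A}$. Write $\n=n\z^{-1}$, $\n'=(n+l)\z^{-1}$ and $\mf l=l\z^{-1}$.

Call an ideal \emph{special} if it has a divisor $\mf e$ with $Y^{1/2}<\N\mf e\le Y$ that is either a proper prime power or composed of primes of norm at most $C_0$. These divisors satisfy $\sum1/\N\mf e\ll Y^{-1/4}$. By \eqref{eq:count} and the divisor bound, the terms with $\n$ or $\n'$ special contribute $O(HY^{-1/5})$, which is acceptable.

Suppose that $\n$ is not special. Arrange its exact prime power divisors by increasing norm of the prime, and let $\mf a$ be the longest initial product of norm at most $Y$. If $\mf a=\n$, or if the next prime $\mf q$ has norm above $Y^{1/2}$, put $r=1$. Otherwise define $r\ge2$ by $Y^{1/(r+1)}<\N\mf q\le Y^{1/r}$. In this second case the power of $\mf q$ in $\n$ has norm at most $Y^{1/2}$, because $\n$ is not special. It follows that $\N\mf a>Y^{1/2}$, and then that $Y^{1/r}>C_0$.

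In both cases the primes of $\mf a$ have norm at most $Y^{1/r}$, and those of $\n\mf a^{-1}$ have norm above $Y^{1/(r+1)}$. Hence
\[
g_1(\n)\le4^{(r+1)/\eta_0}g_1(\mf a).
\]
Define $\mf a'$ and $r'$ from $\n'$ in the same way.

Fix $r,r',\mf a,\mf a'$. The conditions $\mf a\mid\n$ and $\mf a'\mid\n'$ force $(\mf a,\mf a')\mid\mf l$, and they confine $n$ to one class modulo $[\mf a,\mf a']\z$. Moreover $n$ avoids two classes modulo $\p\z$ for each $\p\nmid\mf a\mf a'\mf l$ with $3\le\N\p\le Y^{1/(r+r')}$.

Apply Lemma \ref{lem:sieve} with $Z\asymp H/\N[\mf a,\mf a']\gg Y^{10ds-2}$. By \eqref{eq:count} the remainder is $O(Y^{2s}Z^{1-1/d})=O(Z/Y)$. So the number of such $n$ is
\[
\ll\frac{(r+r')^2H}{\N[\mf a,\mf a'](\log Y)^2}\prod_{\p\mid\mf a\mf a'\mf l}\Bigl(1+\frac1{\N\p}\Bigr)^2 .
\]

We sum over $\mf a$ and $\mf a'$ by Rankin's trick. Put $\alpha=Ar/\log Y$ if $r\ge2$, and $\alpha=0$ if $r=1$. Then $\alpha\le1/10$ and $1\ll e^{-Ar/2}(\N\mf a)^\alpha$. Define $\alpha'$ likewise. After inserting these two factors, we bound the sum by an Euler product. With $q=\N\p$, its factor at $\p\nmid\mf l$ is
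\[
1+\frac{g_1(\p)q^\alpha1_{q\le Y^{1/r}}+g_2(\p)q^{\alpha'}1_{q\le Y^{1/r'}}}{q}+O(q^{-3/2}).
\]
Its factor at $\p\mid\mf l$ is $1+O(1/q)$, because $q^\alpha\le e^A$ for $q\le Y^{1/r}$. We also have
\[
\sum_{\N\p\le Y^{1/r}}\frac{q^\alpha-1}{q}\ll\alpha\sum_{\N\p\le Y^{1/r}}\frac{\log q}q\ll1,
\qquad
\prod_{\p\mid\mf l}\bigl(1+O(1/q)\bigr)\ll\|l\|^{1/2}.
\]
The terms with given $r,r'$ therefore contribute
\[
\ll(r+r')^22^{-r-r'}\|l\|^{1/2}H\,E(g_1,X)E(g_2,X).
\]
Summing over $r$ and $r'$ completes the proof.\qed

\section{Lower bounds in short boxes}\label{sec:lower}
Keep the notation of Theorem \ref{thm:lower}. Let $\sigma=2^{-8d-5}$ be the exponent in Lemma \ref{lem:exp}, and put
\[
\gamma=\frac{\sigma}{80d},\qquad\eta=\frac{\gamma}{10ds},\qquad z=X^\eta .
\]
Fix a nonzero smooth $W_0:\R\to[0,1]$ supported in $[0,1]$. Then $W(t)=\prod_iW_0((t_i-\xi_i)/h_i)$ is supported in $B$. We first count products that fall in $B$.

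\begin{lemma}\label{lem:typeI}
Let $X^{1/8}\le L^d\le X^{1/4}$, and let $\mf c$ be a fractional ideal with $L^d\N\mf c\ll X^{1/2+3\gamma}$. There is $Z\asymp H/\N\mf c$ such that, for all integral ideals $\mf d_1,\mf d_2$ of norm at most $X^\gamma$,
\[
\sum_{a\in\mf d_1\cap[L,2L]^d}\ \sum_{b\in\mf c\mf d_2}W(ab)=\frac{Z}{\N\mf d_1\N\mf d_2}+O(ZX^{-5\gamma}).
\]
\end{lemma}
\begin{proof}
By Poisson summation, the inner sum is
\[
\frac{H}{\sqrt\Delta\,\N(\mf c\mf d_2)\,a^\one}\sum_{\zeta\in(\mf c\mf d_2\mf D)^{-1}}e\Bigl(-\sum_i\frac{\xi_i\zeta_i}{a_i}\Bigr)\prod_i\widehat W_0\Bigl(\frac{h_i\zeta_i}{a_i}\Bigr).
\]
The lattice $\mf d_1$ has a fundamental domain of diameter $O((\N\mf d_1)^{1/d})$, so
\[
\sum_{a\in\mf d_1\cap[L,2L]^d}\frac1{a^\one}=\frac{(\log2)^d}{\sqrt\Delta\,\N\mf d_1}\bigl(1+O(X^\gamma/L)\bigr).
\]
Thus $\zeta=0$ gives the main term with an acceptable error, where $Z=H(\widehat W_0(0)\log2)^d/(\Delta\N\mf c)$.

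We have $L^d\N\mf c/H\ll X^{4\gamma}$. By \eqref{eq:count} and the decay of $\widehat W_0$, we may restrict the remaining frequencies to $|\zeta_i|\le X^{\gamma/d}L/h_i$ with negligible error. There are $O(X^{5\gamma}\N\mf d_2)$ of these.

For such a $\zeta\ne0$ put $u_i=-\xi_i\zeta_i/L$. Since $\zeta$ lies in $(\mf c\mf d_2\mf D)^{-1}$,
\[
|u^\one|\gg\frac{X}{L^d\N(\mf c\mf d_2)}\gg X^{1/2-4\gamma},
\]
and so $\max|u_i|\ge L$. Since every $\xi_j/h_j\ge1$, we also have
\[
|u_i|\le X^\gamma\xi_i/h_i\le X^{1+\gamma}/H\le L^{8d}.
\]
On $[L,2L]^d$ the amplitude $(L^d/a^\one)\prod_i\widehat W_0(h_i\zeta_i/a_i)$ is $O(1)$ and has gradient $O(1/L)$, because $t\widehat W_0'(t)$ is bounded. Finally $\N\mf d_1\le X^\gamma\le L^\sigma$. So Lemma \ref{lem:exp} applies to the sum over $a$.

The nonzero frequencies therefore contribute $O(ZX^{5\gamma}L^{-\sigma})$. This suffices, as $L^\sigma\ge X^{10\gamma}$.
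\end{proof}

\begin{lemma}\label{lem:friable}
Let $\mf s$ be an integral ideal with $\N\mf s\le z$. There are $\gg H/(\N\mf s\log X)$ elements $n\in\z\mf s\cap B$ such that every prime factor $\p$ of $\mf m=n(\z\mf s)^{-1}$ satisfies
\[
z<\N\p\ll HX^{-\gamma}.
\]
\end{lemma}
\begin{proof}
Let $L$ be a power of $2$ with $X^{1/8}\le L^d\le X^{1/4}$. Let $\mf r$ be a prime with
\[
X^{1/2+2\gamma}\le L^d\N(\mf r\mf s)\le X^{1/2+3\gamma}.
\]
Then $X^{1/4}\le\N\mf r\le X^{2/5}$, and for each $L$ Mertens' theorem gives $\sum_{\mf r}1/\N\mf r\gg1$. Put $\mf c=\z\mf s\mf r$.

Give the pair $(a,b)\in(\mf o\cap[L,2L]^d)\times\mf c$ the weight $W(ab)$, and let $\mathcal{A}_\p$ be the set of pairs with $\p\mid ab\mf c^{-1}$. Its indicator function is
\[
1_{a\in\p}+1_{b\in\mf c\p}-1_{a\in\p}1_{b\in\mf c\p}.
\]
By Lemma \ref{lem:typeI}, the hypotheses of Lemma \ref{lem:sieve} hold with $1-\delta(\p)=(1-1/\N\p)^2$, and $r_{\mf e}\ll\tau(\mf e)^2ZX^{-5\gamma}$ for $\N\mf e\le X^\gamma$. Since $z^s\le X^\gamma$, the number of pairs with $ab\in B$ for which $ab\mf c^{-1}$ has no prime factor of norm at most $z$ is
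\[
\gg\frac{H}{\N(\mf r\mf s)(\log X)^2}.
\]

For such a pair put $n=ab$, so that $\mf m=\mf r\cdot(a)\cdot b\mf c^{-1}$. The three factors have norms $O(X^{2/5})$, $O(X^{1/4})$ and $O(X^{1/2-2\gamma})$. Hence $n$ has the required property.

Summing over $\mf r$ and over the $\gg\log X$ values of $L$ gives $\gg H/(\N\mf s\log X)$ quadruples $(L,\mf r,a,b)$. Each $n$ arises from $O(1)$ of them. Indeed $\mf m$ has at most $2/\eta$ prime factors, so there are $O(1)$ choices for $\mf r$ and for the ideal $(a)$. That ideal determines $L$, and the generator $a\in[L,2L]^d$, up to $O(1)$ choices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Fix $\mf s$ and consider the elements given by Lemma \ref{lem:friable}. By \eqref{eq:count}, the number for which $\mf m$ is not squarefree is
\[
\ll\sum_{z<\N\p\ll HX^{-\gamma}}\Bigl(1+\frac{H}{\N(\mf s\p^2)}\Bigr)\ll\frac{H}{z\N\mf s}.
\]

Next let $\p$ be a prime in the same range with $g(\p)<\kappa$. Sieve the elements of $\z\mf s\p\cap B$ by the primes of norm at most $z$. Here $Z\asymp H/\N(\mf s\p)\gg z^{10ds-1}$, so the remainder in Lemma \ref{lem:sieve} is $O(z^sZ^{1-1/d})=O(Z/z)$. Thus $\p$ divides $\mf m$ for $O(H/(\N(\mf s\p)\log X))$ of our elements. All such $\p$ together remove $O(\beta H/(\N\mf s\log X))$ elements.

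The constants so far depend only on $\F$. We can therefore choose $\beta=\beta(\F)$ so that $\gg H/(\N\mf s\log X)$ elements remain. Each satisfies $g(n)=g(\mf s)g(\mf m)\ge\kappa^{2/\eta}g(\mf s)$. Since $n$ determines $\mf s$,
\[
\sum_{n\in\z\cap B}g(n)\gg_\kappa\frac{H}{\log X}\sum_{\N\mf s\le z}\frac{g(\mf s)}{\N\mf s}.
\]

Give each squarefree $\mf s$ composed of primes of norm at most $z^{1/10}$ a probability proportional to $g(\mf s)/\N\mf s$. The mean of $\log\N\mf s$ is at most
\[
4\sum_{\N\p\le z^{1/10}}\frac{\log\N\p}{\N\p}\le\tfrac12\log z .
\]
By Markov's inequality,
\[
\sum_{\N\mf s\le z}\frac{g(\mf s)}{\N\mf s}\ge\frac12\prod_{\N\p\le z^{1/10}}\Bigl(1+\frac{g(\p)}{\N\p}\Bigr)\gg E(g,X)\log X.\qedhere
\]
\end{proof}

\section{Counting the exceptional forms}\label{sec:count}
We prove Proposition \ref{prop:count}. Put $\LL=\log Q$. Implied constants may depend on $m_0$, which is chosen below in terms of $\F$.

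\begin{proof}[Proof of (a)]
By \eqref{eq:density}, at most $e^{O(v)}$ of the representations $\sym^mf$ have a zero in the disc. It remains to show that $f\mapsto\sym^mf$ has bounded fibres.

Suppose that $\sym^mf\cong\sym^mf'$. Taking tensor squares of the Satake parameters gives
\[
\boxplus_{j=0}^m\sym^{2j}f\cong\boxplus_{j=0}^m\sym^{2j}f'.
\]
The uniqueness of isobaric decompositions \cite{JS} then gives $\ad f\cong\ad f'$. By Ramakrishnan \cite{Ra}, $f'$ is a twist of $f$. The twisting character is quadratic or trivial, and unramified at all finite places, so there are $O(1)$ possibilities.
\end{proof}

\begin{lemma}\label{lem:primes}
Fix $\phi\in C_c^\infty(\R_+)$. If $f$ is regular, $1\le m\le m_0$ and $t\ge v^{-399/400}$, then
\[
\sum_\p\frac{\lambda(\p^m)}{\N\p}\,\phi\Bigl(\frac{\log\N\p}{t\LL}\Bigr)\ll_\phi\frac1v .
\]
\end{lemma}
\begin{proof}
As $t\LL\ge v^{1/400}$, we may insert the higher prime powers at a cost of $O(1/v)$. The explicit formula then turns the sum into
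\[
-\sum_\varrho\int_0^\infty\phi(u)e^{(\varrho-1)t\LL u}\,\frac{du}u,
\]
where $\varrho$ runs over all zeros of $L(s,\sym^mf)$, including the trivial ones. Since $\Re\varrho\le1$, partial integration bounds each integral by $O_J((|\varrho-1|t\LL)^{-J})$.

For $r\ge1$ there are $O(r^2)$ zeros with $|\varrho-1|\le r/\LL$. When $r\le\LL$ this follows from \eqref{eq:hadamard} at $1+r/\LL$, and when $r>\LL$ from the usual count of zeros. There are no zeros with $|\varrho-1|<v/\LL$. A dyadic summation gives the bound $O(v^2(vt)^{-J})$, and we take $J=1200$.
\end{proof}

\begin{proof}[Proof of (b)]
Any polynomial in $\lambda(\p)$ equals its Sato--Tate mean plus a linear combination of the $\lambda(\p^m)$ with $m\ge1$. We use two polynomials $P_0$ and $P_1$, and take $m_0\ge2$ at least as large as their degrees.

Choose $\phi\ge0$ equal to $1$ on $[\eta,1]$, and put $I=\int\phi(u)\,du/u$. Choose $P_0\ge0$ on $[-2,2]$ with $P_0(0)=2$ and Sato--Tate mean at most $\beta/2I$. Then choose $\kappa$ so that $P_0(x)\ge1$ for $x^2<\kappa$. Apply Lemma \ref{lem:primes} with $t=\log X/\LL\ge1/2$, and use Mertens' theorem for the constant term. The left side of \eqref{eq:good} is then at most $\beta/2+O(1/v)$. This is at most $\beta$ if $v_0$ is large.

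The Sato--Tate mean of $(|x|-1)^2$ is $2-16/(3\pi)>0.302$. Choose $P_1\le(|x|-1)^2$ on $[-2,2]$ with mean at least $0.301$. Now take $\phi\ge0$ supported in $[1/2,2]$ with $\sum_{j\in\mathbb{Z}}\phi(2^ju)=1$. Sum Lemma \ref{lem:primes} over those $t=2^{-j}$ lying in $[v^{-399/400},1/2]$. The total weight given to a prime is at most $1$, and it vanishes for $\N\p>Q$. Hence
\[
\mathcal{D}(f)\ge0.301\cdot\tfrac{399}{400}\log v-O(1)\ge\tfrac3{10}\log v-O(1).\qedhere
\]
\end{proof}

\section{The total mass of almost every horocycle}\label{sec:ae}
We prove Theorem \ref{thm:ae}. The horocycles are parametrized by the group $\mathcal{G}=\F^*\backslash\mathbb{A}^*/\hat{\mf o}^*$. It has one component $\R_+^d/\mf o_+^*$ for each cusp $\z$, on which the idele norm is $|y|=y^\one\N\z$. Let $[\n]\in\mathcal{G}$ be the inverse of a finite idele generating $\n$, so that $|[\n]|=\N\n$.

On the identity component put $V(y)=\sum_{u\in\mf o_+^*}y^\one w(4\pi uy)$, and put $V=0$ elsewhere. Then $\int V\asymp1$, and \eqref{eq:fourier} says that $\nu_{f,y}(1)=M[\lambda^2](y)$, where
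\begin{equation}\label{eq:m}
M[g](y)=\frac{c_\F}{L(1,\ad f)}\sum_\n\frac{g(\n)}{\N\n}V([\n]y).
\end{equation}
Applied to incomplete Eisenstein series, \eqref{eq:que} shows that $M[\lambda^2]\to1$ weakly. It therefore suffices to prove that, outside an exceptional set, these functions are precompact in $L^1(\Omega)$ for each compact $\Omega\subset\mathcal{G}$.

\subsection*{The exceptional set}
Group the forms into ranges $Q\le K<Q^2$ with $Q=2^{2^j}$, and put $\LL=\log Q$ and $v=(\log\LL)^2$. For a unitary character $\chi$ of $\mathcal{G}$, let $\|\chi\|$ be the largest absolute value of its archimedean frequencies. Discard $f$ if, for some $\chi$ with $\|\chi\|\le Q^2$, the function $L(s,\ad f\otimes\chi)$ vanishes in the region
\[
\Re s>1-v/\LL,\qquad|\Im s|\le Q .
\]
The representation $\ad f\otimes\chi$ determines $\chi^3$. It therefore determines $\chi$, and then $f$, up to $O(1)$ choices. By \eqref{eq:density} we discard $e^{O(v)}$ forms in each range, as required.

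For large $Q$ the functions $L(s,\chi)$ have no zeros in this region. This follows from Coleman's zero-free region \cite{Co}, which here has width $\gg\LL^{-2/3}(\log\LL)^{-1/3}$.

Fix $0<t<1/10$, and let $\phi$ be the dyadic partition of unity from \S\ref{sec:count}. For $Q^t\le P\le Q$ and $\|\chi\|\le Q^2$, the explicit formula gives
\begin{equation}\label{eq:twisted}
\begin{split}
\sum_\p\frac{\lambda(\p^2)\chi([\p])}{\N\p}\phi\Bigl(\frac{\N\p}P\Bigr)&=O_t(\LL^{-2}),\\
\sum_\p\frac{\chi([\p])}{\N\p}\phi\Bigl(\frac{\N\p}P\Bigr)&=O\Bigl(\frac1{(1+\|\chi\|)\log P}\Bigr)+O_t(\LL^{-2}).
\end{split}
\end{equation}
Indeed the zeros contribute $O(\LL e^{-tv})$, and there is a pole only when $\chi$ is a power of the idele norm.

\subsection*{Factorization}
Let $\mathcal{P}$ be the set of primes with $Q^t<\N\p\le Q^{1/10}$, and let $\omega_{\mathcal P}(\n)$ count those dividing $\n$. Put $g_0=\lambda^21_{\omega_{\mathcal P}=0}$ and $g_1=\lambda^2/(1+\omega_{\mathcal P})$. Ramar\'e's identity
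\[
\lambda(\n)^2=g_0(\n)+\sum_{\p\mf m=\n,\ \p\in\mathcal{P}}\lambda(\p)^2g_1(\mf m)
\]
holds unless $\p^2\mid\n$ for some $\p\in\mathcal{P}$. In that case both sides are $O(\tau(\n)^3)$. Integrating \eqref{eq:m} term by term, we see that such $\n$ contribute $O(Q^{-t}\LL^{O(1)})$ in $L^1(\Omega)$.

The proof of Theorem \ref{thm:individual}(a) applies with $g_0\in\mathcal{M}$ in place of $\lambda^2$. Together with \eqref{eq:twisted} for $\chi=1$, it shows that on $\Omega$, for large $Q$,
\[
M[g_0]\ll\exp\Bigl(-\sum_{\p\in\mathcal{P}}\frac{\lambda(\p)^2}{\N\p}\Bigr)\ll t .
\]
Up to height $K^{1/3}$ we have $0\le M[g_1]\le M[\lambda^2]\ll1$. The same proof gives $\nabla M[g_1]\ll K^{1/2}\le Q$ there, since $y_i\partial/\partial y_i$ multiplies the terms with $n\in B_j$ by $O(k_i^{1/2}(1+\|j\|))$.

It follows that, in $L^1(\Omega)$,
\[
M[\lambda^2]=\sum_PU_P+O(t)+o(1),\qquad
U_P(y)=\sum_\p\frac{\lambda(\p)^2}{\N\p}\phi\Bigl(\frac{\N\p}P\Bigr)u_P([\p]y).
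\]
Here $P$ runs over the powers of $2$ in $[2Q^t,Q^{1/10}/2]$, and $u_P(y)=M[g_1](y)\Psi(|y|/P)$ for a fixed $\Psi\in C_c^\infty(\R_+)$ equal to $1$ on a sufficiently long interval. The primes at the two ends of $\mathcal{P}$ are absorbed in the term $o(1)$.

\subsection*{Compactness}
We have $\|u_P\|_2\ll1$ and $\|\nabla u_P\|_2\ll Q$. So the frequencies $\|\chi\|>Q^2$ contribute $O(1/Q)$ to $U_P$ in $L^2(\mathcal{G})$. At the other frequencies, the Fourier multiplier taking $u_P$ to $U_P$ is the sum of the two expressions in \eqref{eq:twisted}.

Since $\sum_P1/\log P\ll\log(1/t)$, Plancherel's theorem shows that $\sum_PU_P$ is bounded in $L^2(\mathcal{G})$. It also shows that the part with frequencies $\|\chi\|>R$ has norm $O(R^{-1}\log(1/t))+o(1)$. For fixed $t$ and $R$, the remaining parts form a bounded equicontinuous family. Choosing $t$ small and then $R$ large proves precompactness.\qed

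\appendix
\section{An exponential sum}\label{sec:exp}

\begin{lemma}\label{lem:exp}
Put $\sigma=2^{-8d-5}$. Let $L\ge2$, and let $u\in\R^d$ satisfy $L\le U\le L^{8d}$, where $U=\max|u_i|$. Let $\mf d$ be an integral ideal of norm $q\le L^\sigma$. Let $\Psi$ be a function on $[L,2L]^d$ with $\Psi\ll1$ and $\nabla\Psi\ll1/L$. Then
\[
\sum_{a\in\mf d\cap[L,2L]^d}\Psi(a)\,e\Bigl(\sum_i\frac{u_iL}{a_i}\Bigr)\ll L^{d-\sigma}.
\]
\end{lemma}
\begin{proof}
We may assume that $L$ is large. The rational integer $q$ lies in $\mf d$. Replace $a$ by $a+qt$ and average over the integers $1\le t\le T=\lfloor L^{9/10}/q\rfloor$. The sum is then
\[
\ll L^{d-1/10}+\sum_{a\in\mf o\cap[L,2L]^d}\frac1T\Bigl|\sum_{t\le T}e(\Phi_a(t))\Bigr|,\qquad\Phi_a(t)=\sum_i\frac{u_iL}{a_i+qt}.
\]

Choose the integer $r$ with $L^{-3/2}<UL^{-r}\le L^{-1/2}$. Then $2\le r\le8d+1$, and so $q^r\le L^{1/4}$. We have
\[
|\Phi_a^{(r)}(t)|=r!\,(q/L)^r\,\Bigl|G\Bigl(\frac{a+qt}{L}\Bigr)\Bigr|,\qquad G(x)=\sum_iu_ix_i^{-r-1}.
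\]

Near $[1,2]^d$ we have $\nabla G\ll U$, and one partial derivative of $G$ has constant sign and size $\gg U$. Hence the set on which $|G|\le2UL^{-1/20}$ has measure $O(L^{-1/20})$. It follows that only $O(L^{d-1/20})$ points $a$ satisfy $|G(a/L)|\le UL^{-1/20}$. We bound their contribution trivially.

For any other $a$, the value of $G$ changes by $O(UL^{-1/10})$ as $t$ runs over $[0,T]$. So $|\Phi_a^{(r)}|\asymp\Lambda$ on that interval, for some $\Lambda$ with $L^{-31/20}\ll\Lambda\ll L^{-1/4}$. Van der Corput's derivative test \cite[Theorems 5.9, 5.11, 5.13]{Ti} gives
\[
\frac1T\sum_{t\le T}e(\Phi_a(t))\ll\Lambda^{1/(2^r-2)}+\bigl(T^{4-2^{3-r}}\Lambda\bigr)^{-1/(2^r-2)}.
\]
Since $T\gg L^{17/20}$, we have $T^{4-2^{3-r}}\Lambda\ge T^2\Lambda\gg L^{1/8}$. The right side is therefore $O(L^{-2^{-r-3}})=O(L^{-\sigma})$.
\end{proof}

\end{document}
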